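\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[The $\phi^4$ kink without symmetry]{The $\phi^4$ kink without symmetry: asymptotic stability to all orders in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

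\begin{document}

\begin{abstract}
Kowalczyk, Martel and Mu\~noz proved that the kink of the one-dimensional $\phi^4$ model is asymptotically stable under odd perturbations in the energy space. We consider arbitrary perturbations of size $\ve$ in that space. We show that the kink has a limiting mean velocity, and that for large times the local energy distance from the solution to the kink with this velocity is $O(\ve^N)$ for every $N$. The main difficulty is the even threshold resonance. We treat it with an almost convexity property of the potential of the stress-energy tensor, and with a Fermi Golden Rule at the threshold. Whether the distance tends exactly to zero is left open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The $\phi^4$ model on the line is the equation $\partial_t^2\phi-\partial_x^2\phi=\phi-\phi^3$, whose kink is $\tanh(x/\sqrt2)$. We divide $t$ and $x$ by $\sqrt2$ and work with
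\begin{equation}\label{eq}
\Box\phi+W'(\phi)=0,\qquad \Box=\partial_t^2-\partial_x^2,\qquad W(\phi)=\tfrac12(1-\phi^2)^2 .
\end{equation}
The kink becomes $H(x)=\tanh x$. We write $\bphi=(\phi,\partial_t\phi)$ and $\cH=H^1\times L^2$. The kink of velocity $c$ has Cauchy data
\[
\bH_c(x)=\big(H(\gamma x),-c\gamma H'(\gamma x)\big),\qquad \gamma=(1-c^2)^{-1/2}.
\]

Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that a small \emph{odd} perturbation of $\bH_0$ in $\cH$ tends to zero on bounded intervals. They conjectured that the symmetry is unnecessary. We remove it, at the price of a remainder smaller than any power of the size of the data.

\begin{theorem}\label{TH}
There is $\ve_0>0$ with the following property. Let $0<\ve\le\ve_0$ and let $\phi$ be a solution of \eqref{eq} with
\begin{equation}\label{data}
\|\bphi(0)-\bH_0\|_{\cH}\le\ve .
\end{equation}
Then there are velocities $c_\pm=O(\ve)$ and a function $y:\R\to\R$ such that $y(t)/t\to c_\pm$ as $t\to\pm\infty$ and, for every $N\ge1$ and every bounded interval $I$,
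\begin{equation}\label{main}
\limsup_{t\to\pm\infty}\big\|\bphi(t,y(t)+\cdot)-\bH_{c_\pm}\big\|_{\cH(I)}\le C_{N,I}\,\ve^N .
\end{equation}
The constant depends only on $N$ and $I$.
\end{theorem}

No symmetry, decay or additional regularity is assumed, and no numerical computation is used. Orbital stability gives \eqref{main} for $N=1$. We know of no earlier result for general data that gives a larger exponent, or the existence of $c_\pm$.

\begin{remark}
The theorem is false for the sine-Gordon equation when $N>2$. That equation has time-periodic wobbling kinks at distance $\ve$ from the kink whose local amplitude is of order $\ve^2$, see \cite{PP}. For \eqref{eq}, the existence of wobbling kinks near $H$ is an open question \cite{KM2}. Theorem \ref{TH} shows that the local amplitude of any such solution is $O(\ve^N)$ for all $N$.
\end{remark}

\begin{remark}
We do not prove the full conjecture of \cite{KMM}, which asks for $0$ on the right of \eqref{main}. The following heuristic, not used below, indicates what remains. Near the vacua, \eqref{eq} has formal breathers that solve it to all orders and radiate at an exponentially small rate \cite{SK}. A kink placed between two distant breathers is again a formal solution to all orders, and its core oscillates with exponentially small amplitude. The conjecture excludes exact solutions of this kind, which seems to require information beyond all orders. Even for breathers alone, the nonexistence theorem of \cite{GGSZ} concerns profiles with a single bump.
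\end{remark}

\subsection{Discussion of related results}
Orbital stability is due to Henry, Perez and Wreszinski \cite{HPW}. The operator linearized at $H$ has a translation mode, an internal mode and a threshold resonance. Oddness removes the first and the last. The internal mode is damped by radiation, through the mechanism found by Sigal \cite{Sig} and Soffer and Weinstein \cite{SW}. The result of \cite{KMM} was extended to other potentials, still for odd data, in \cite{KM1,CM}.

Without symmetry, Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV} gave a criterion for asymptotic stability that excludes internal modes and resonances. Chen, Li and Yang \cite{CLY} recently allowed one internal mode, and they report independent work of Kowalczyk and Martel with several. The theorem of \cite{CLY} assumes that there is no threshold resonance. It applies to certain perturbations of the $\phi^4$ potential, but not to \eqref{eq}.

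In the presence of a resonance, the closest energy space result is that of Palacios and Pusateri \cite{PP}. They bound the local energy, integrated against $dt/\langle t\rangle$, up to times $\exp(c\ve^{-\beta})$ with $\beta<4/3$. Their theorems concern even perturbations of the cubic Klein-Gordon soliton and odd perturbations of the sine-Gordon kink.

In weighted spaces, Delort and Masmoudi \cite{DM} obtained decay rates for odd perturbations of $H$ on a long finite time interval. The sine-Gordon kink is asymptotically stable in such spaces \cite{LS,CL}, where the quadratic interaction of the resonance with itself has a null structure. Lindblad, L\"uhrmann, Schlag and Soffer \cite{LLSS} showed in model problems that, without this structure, the interaction slows the decay by a logarithm. Here we use the same interaction as a damping mechanism.

\section{Outline of the proof}

By time reversal we only consider $t\to+\infty$, and we write $c=c_+$.

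\medskip
1. \emph{Almost convexity.} Conservation of energy and momentum says that the stress-energy tensor is the Hessian of a function $\cU(t,x)$. Where the energy density is low, this Hessian is almost nonnegative on average. A maximum principle, which tests $\cU$ only at such places, shows that $\cU$ is almost convex at large scales. This gives the velocity $c$. It also shows that, at late times, little radiation crosses suitably chosen lines parallel to the path of the kink.

\medskip
2. \emph{Radiation away from the kink.} Every wave of nonzero frequency must cross one of these lines, in the future or in the past. We follow it to the line, through a background that may contain slow breathers. Each time the frequency threshold is multiplied by $100$, we gain a fixed power of $\ve$. Hence the radiation at frequencies $|\xi|\ge\lambda$ is eventually $O(\ve^K)$, for all $\lambda>0$ and all $K$.

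\medskip
3. \emph{Fermi Golden Rule.} Suppose that the perturbation near the kink has size $\beta\gtrsim\ve^N$. By the previous step, it is close to a combination of the internal mode and the two threshold solutions. Any such combination emits radiation of size $\beta^2$, which is a contradiction.

\medskip
Several tools come from elsewhere. Lindblad and Tao \cite{LT} used the two conservation laws to obtain decay for a one-dimensional wave equation. Convex functions that avoid clusters are familiar from $N$-body scattering \cite{Graf}, and sup-convolutions from viscosity solutions. Step 2 uses Shatah's normal form \cite{Sha} and a transversality estimate in the spirit of Glimm \cite{Gli}, Alinhac \cite{Ali} and Ifrim and Tataru \cite{IT}. Step 3 uses the Darboux transformation as in \cite{KMMV,KM1}.

\medskip
\emph{Notation.} We set $D=-i\partial_x$, $\Lambda(\xi)=(4+\xi^2)^{1/2}$ and $\Lambda=\Lambda(D)$. A \emph{free wave} is a solution of $(\Box+4)w=0$. We fix an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$, and put $P_{>\lambda}=1-\chi(D/\lambda)$.

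\section{Preliminaries}

\subsection{Orbital stability and modulation}
We use the following known result.

\begin{proposition}[\cite{HPW}, see also \cite{KMMV}]
If \eqref{data} holds with $\ve$ small, then $\phi$ is global and $\sup_t\inf_y\|\bphi(t,y+\cdot)-\bH_0\|_{\cH}\lesssim\ve$.
\end{proposition}

Since $\|\phi(t+1)-\phi(t)\|_{L^2}\lesssim\ve$, admissible centers at consecutive integer times differ by $O(\ve)$. Interpolating them gives a smooth function $X$ with
\begin{equation}\label{orb}
\|\bphi(t,X(t)+\cdot)-\bH_0\|_\cH+|X'(t)|+|X''(t)|\lesssim\ve .
\end{equation}
A property of points $(t_0,y)$ holds \emph{eventually} if, for each $R>0$, it holds whenever $|y-X(t_0)|\le R$ and $t_0$ is large enough. How large may depend on $R$, on the solution and on all fixed parameters.

Let $Y_0=H'$ and $\Phi_t(\sigma,y)=\int\big(\bphi(t,y+x)-\bH_\sigma(x)\big)Y_0(x)\,dx\in\R^2$. On a fixed neighborhood of $(0,X(t))$, the Jacobian of $\Phi_t$ is close to a fixed invertible matrix. So $\Phi_t$ has a unique zero $(\sigma(t),y(t))$ there, and on this neighborhood
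\begin{equation}\label{lip}
|\sigma-\sigma(t)|+|y-y(t)|\lesssim|\Phi_t(\sigma,y)| .
\end{equation}
We define
\[
\varphi(t)=(\varphi_1,\varphi_2)(t)=\bphi(t,y(t)+\cdot)-\bH_{\sigma(t)} .
\]
Both components are orthogonal to $Y_0$, and $\|\varphi\|_\cH+|\sigma|+|y-X|\lesssim\ve$.

\subsection{The linearized operator and the Fermi Golden Rule}
Let
\[
\cL=-\partial_x^2+6H^2-2,\qquad \cA=(-\partial_x+2H)(-\partial_x+H)=\partial_x^2-3H\partial_x+3H^2-1 .
\]
Direct computation gives
\[
\cL\cA=\cA\Lambda^2,\qquad \cA^*=\partial_x^2+3H\partial_x+2,\qquad \cA^*\cA=\Lambda^2(\Lambda^2-3).
\]
The kernel of $\cA^*$ is spanned by $Y_0$ and $Y_1=H\sech x$, with $\cL Y_0=0$ and $\cL Y_1=3Y_1$. Thus $\cA(\cA^*\cA)^{-1}\cA^*$ is the orthogonal projection onto $\{Y_0,Y_1\}^\perp$. The solutions of $\cL Y=4Y$ are spanned by
\[
Y_2=\cA1=3H^2-1,\qquad Y_3=\cA x=xY_2-3H .
\]

Let $F$ be a linear combination of Schwartz functions and functions $x^iH^n$. Its Fourier transform is smooth away from the origin, because $H'$ is Schwartz. In this sense we define, for $k\ne0$,
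\[
\mathcal I(F,k)=\int \cA(e^{ikx})\,H F\,dx .
\]

\begin{lemma}\label{FGR}
We have $\mathcal I(Y_1^2,2\sqrt2)\neq0$. If $A,B\in\mathbb C$ and $\mathcal I\big((AY_2+BY_3)^2,k\big)=0$ for both $k=\pm2\sqrt3$, then $A=B=0$.
\end{lemma}

\begin{proof}
For imaginary $s\ne0$, let $J(s)=\int He^{sx}dx=-\pi/\sin(\pi s/2)$. From $(H^n)'=n(H^{n-1}-H^{n+1})$ we get $\int H^ne^{sx}dx=j_n(s)J(s)$, where $j_0=0$, $j_1=1$ and $j_{n+1}=j_{n-1}+sj_n/n$. Thus
\begin{gather*}
j_2=s,\quad j_3=1+\tfrac{s^2}2,\quad j_4=\tfrac{4s}3+\tfrac{s^3}6,\quad j_5=1+\tfrac{5s^2}6+\tfrac{s^4}{24},\\
j_6=\tfrac{23s}{15}+\tfrac{s^3}3+\tfrac{s^5}{120},\quad j_7=1+\tfrac{49s^2}{45}+\tfrac{7s^4}{72}+\tfrac{s^6}{720}.
\end{gather*}
With $\kappa=ik$ we have $\cA e^{\kappa x}=(3H^2-3\kappa H+\kappa^2-1)e^{\kappa x}$. Since $HY_1^2=H^3-H^5$,
\[
\mathcal I(Y_1^2,k)=\tfrac1{48}\kappa^2(4-\kappa^2)(2+\kappa^2)J(\kappa),
\]
which equals $12J(\kappa)\ne0$ when $\kappa^2=-8$.

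Now let $\kappa^2=-12$. We have
\[
H(AY_2+BY_3)^2=(A+Bx)^2p_0+2B(A+Bx)p_1+B^2p_2,
\]
with $p_0=9H^5-6H^3+H$, $p_1=3H^2-9H^4$ and $p_2=9H^3$. Write $\int(3H^2-3\kappa H-13)p_ie^{sx}dx=m_i(s)J(s)$. Then $m_2(\kappa)=288$ and
\begin{align*}
m_0(s)&=-40-\tfrac{213}5s^2-3s^4+\tfrac3{80}s^6-\kappa\big(\tfrac{102}5s+6s^3+\tfrac9{40}s^5\big),\\
m_1(s)&=\tfrac{438}5s+12s^3-\tfrac9{40}s^5+\kappa\big(18+18s^2+\tfrac98s^4\big).
\end{align*}
At $s=\kappa$ these give
\[
m_0=-256,\qquad m_0'=-m_1=\tfrac{624}5\kappa,\qquad m_0''+2m_1'+m_2=\tfrac{1464}5-\tfrac{2904}5+288=0 .
\]
Multiplication by $x$ corresponds to $\partial_s$. Hence, with $f(k)=1/\sinh(\pi k/2)$,
\[
\mathcal I\big((AY_2+BY_3)^2,k\big)=-256(A+B\partial_s)^2J(\kappa)=-256\,i\pi\big(A^2f-2iABf'-B^2f''\big)(k).
\]
The functions $f,f''$ are odd, $f'$ is even, and none of them vanishes. The two conditions therefore give $AB=0$ and $A^2f=B^2f''$, so $A=B=0$.
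\end{proof}

\section{Convexity arguments}

\subsection{The stress at places of low energy}
Set
\[
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad p=-\phi_t\phi_x,\qquad \fs=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi).
\]
Then $e_t+p_x=0$ and $p_t+\fs_x=0$. So there is a Lipschitz $C^1$ function $\cU$ with
\[
\cU_x=\int_{-\infty}^xe,\qquad \cU_t=-\int_{-\infty}^xp,\qquad \cU_{tt}=\fs .
\]
It is convex in $x$. With $D_v=\partial_x+v\partial_t$, we have
\begin{equation}\label{sv}
\fs_v:=(\partial_t+v\partial_x)^2\cU=(D_v\phi)^2+(1-v^2)\big(\tfrac12(\phi_t^2-\phi_x^2)-W(\phi)\big).
\end{equation}
By \eqref{orb}, the total energy is $E=\frac43+O(\ve^2)$, and
\begin{equation}\label{tail}
\int_{|x-X(t)|\ge R}e(t,x)\,dx\lesssim\ve^2+e^{-R}.
\end{equation}
We also use the local energy inequality: the energy crossing a spacelike segment inside $\{|t-t_0|+|x-x_0|\le R\}$ is at most $\int_{|x-x_0|\le R}e(t_0)$.

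\begin{lemma}\label{stress}
There is $\mu_0>0$ with the following property. Let $|v|\le\frac12$, $r\ge1$ and $\int_{|x-x_0|\le2r}e(t_0)\le\mu\le\mu_0$. On the square $\Sigma=\{|t-t_0|,|x-x_0|\le r\}$, one of the functions $u=\pm\phi-1$ is $O(\mu^{1/2})$. If $\zeta$ is smooth, supported in $\Sigma$, and $|\partial^\alpha\zeta|\lesssim r^{-|\alpha|}$ for $|\alpha|\le2$, then
\[
\iint\zeta^2\fs_v\ge\frac12\iint\zeta^2\big((D_vu)^2+u^4\big)-C\Big(\frac\mu r+r\mu^3\Big).
\]
\end{lemma}

\begin{proof}
Each time slice of $\Sigma$ carries energy at most $\mu$. This gives the bound on $u$, and also $r^{-2}\|u\|_{H^1(\Sigma)}^2\lesssim m:=\mu/r$. Below, $\|\cdot\|$ is the norm of $L^2(\R^2)$. Since $(\Box+4)u=-6u^2-2u^3$, formula \eqref{sv} becomes
\begin{equation}\label{sv2}
\fs_v=(D_vu)^2+(1-v^2)\big(\tfrac14\Box(u^2)+u^3+\tfrac12u^4\big).
\end{equation}
Integration by parts gives $|\iint\zeta^2\Box(u^2)|\lesssim m$.

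\emph{Quartic term.} On almost every line $t=\mathrm{const}+vx$, the integral of $u^2$ over the part in $\Sigma$ is $O(\mu)$. On such a line,
\[
\int\zeta^2u^4\lesssim\mu\sup(\zeta u)^2\lesssim\mu^{3/2}\Big(\int|D_v(\zeta u)|^2\Big)^{1/2}.
\]
Integrating over the lines that meet $\Sigma$, we get for every $\delta>0$
\begin{equation}\label{quart}
\|\zeta u^2\|^2\le\delta\|\zeta D_vu\|^2+C_\delta(m+r\mu^3).
\end{equation}

\emph{Cubic term.} Let $\Pi$ be convolution in time with an even symbol $\pi(\tau)\in C_c^\infty$, equal to $1$ for $1.9\le|\tau|\le2.4$ and supported in $1.7<|\tau|<2.6$. The common zeros of $\xi+v\tau$ and $\tau^2-\xi^2-4$ satisfy $2\le|\tau|\le4/\sqrt3$. Hence $|1-\pi(\tau)|\lesssim|\xi+v\tau|+|\tau^2-\xi^2-4|$.

Put $u_1=\Pi(\mathbf 1_\Sigma u)$. Commuting $\zeta$ with $\Pi$ costs a factor $1/r$, so
\[
\|\zeta(u-u_1)\|\lesssim\|D_v(\zeta u)\|+\|(\Box+4)(\zeta u)\|+m^{1/2}\lesssim\|\zeta D_vu\|+\|\zeta u^2\|+m^{1/2}.
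\]
Similarly, $u_1^2\lesssim|\check\pi|*(\mathbf 1_\Sigma u^2)$ gives $\|\zeta u_1^2\|\lesssim\|\zeta u^2\|+m^{1/2}$. The time spectrum of $u_1^3$ avoids $(-\frac12,\frac12)$. Two integrations by parts in time then give $|\iint\zeta^2u_1^3|\lesssim r^{-2}\|u_1\|_{L^3}^3\lesssim m$. Therefore
\[
\Big|\iint\zeta^2u^3\Big|\lesssim\big(\|\zeta D_vu\|+\|\zeta u^2\|+m^{1/2}\big)\big(\|\zeta u^2\|+m^{1/2}\big).
\]
Insert this in \eqref{sv2}, and use Young's inequality and \eqref{quart} with $\delta$ small.
\end{proof}

\subsection{Almost convexity of $\cU$}
Let $\eta=\ve^{1/5}$. Define a convex $C^{1,1}$ function $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and
\[
\Psi''=\eta^{-1}\ \text{ where }\eta<\Psi'<E-\eta,\qquad \Psi''=1\ \text{ elsewhere}.
\]
The steep part of $\Psi'$ accounts for the energy of the kink. Note that $\Psi'(\rho)\in[0,E]$ implies $\rho\in[0,4\eta]$. For $\ell>0$ put
\[
G_\ell(t,y)=\max_{\rho\in\R}\big(\cU(t,y+\ell\rho)-\ell\Psi(\rho)\big).
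\]
At a maximum, $\Psi'(\rho)=\cU_x\in[0,E]$. Hence $|G_\ell-G_{\ell'}|\lesssim|\ell-\ell'|$ and $|G_\ell-\cU|\lesssim\ell$.

\begin{proposition}\label{convex}
Let $\ell\ge\ve^{-1}$, $|v|\le\frac14$ and $g(t)=G_\ell(t_0+t,y+vt)$. For $t_1\ne0$ and $t$ between $0$ and $t_1$,
\[
g(t)-g(0)\le\frac t{t_1}\big(g(t_1)-g(0)\big)+C\big(\ell^{1/2}+\ell^{-1/2}|t|\big),
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
By translation and time reversal, assume $t_0=y=0$ and $t_1>0$. Set $\delta=\ell^{-1/2}$, $\ell(t)=\ell+\delta t$ and $r=r(t)=\ell(t)^{1/2}$. Fix $\zeta_0\in C_c^\infty((-1,1)^2)$ with $\iint\zeta_0^2=1$, and define
\[
\tilde\cU(t,x)=\iint\zeta_0^2(z)\,\cU\big((t,x)+r(t)z\big)\,dz,\qquad
\tilde g(t)=\max_\rho\big(\tilde\cU(t,vt+\ell(t)\rho)-\ell(t)\Psi(\rho)\big).
\]
Then $|\tilde g(t)-g(t)|\lesssim r(t)+\delta t\lesssim\ell^{1/2}+\delta t$. Fix $t>0$ and a maximizer $\rho\in[0,4\eta]$, and let $x=vt+\ell(t)\rho$.

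\medskip
{\bf Step 1.} \emph{The energy near $(t,x)$ is $O(1/r)$.} By the local energy inequality and maximality,
\[
r\int_{|x'-x|\le7r}e(t,x')\,dx'\le\tilde\cU(t,x+10r)+\tilde\cU(t,x-10r)-2\tilde\cU(t,x)\le100\sup_{|\rho'-\rho|\le10/r}\Psi''(\rho').
\]
So this energy is $O(1/(\eta r))=O(\ve^{3/10})$, which forces $|x-X(t)|\ge6r$. By \eqref{tail}, $\Psi'(\rho)=\tilde\cU_x(t,x)$ is then within $O(\ve^2)$ of $0$ or of $E$. Thus $\Psi''=1$ on $[\rho-\frac\eta2,\rho+\frac\eta2]$. Since $10/r\ll\eta$, the same inequality now bounds the energy by $C/r$.

\medskip
{\bf Step 2.} \emph{Second derivative.} Freeze $\rho$ and let $h(s)=\tilde\cU(s,vs+\ell(s)\rho)-\ell(s)\Psi(\rho)$. This smooth function touches $\tilde g$ from below at $s=t$. The point $vs+\ell(s)\rho$ moves with the constant velocity $v'=v+\delta\rho$, and $\ell(s)$ is affine. Using $|\nabla^2\cU|\lesssim e$ and Step 1, we find
\[
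h''(t)=\iint\zeta_0^2(z)\,\fs_{v'}\big((t,x)+rz\big)\,dz+O\big(|r'|r^{-2}+|r''|\big).
\]
Lemma \ref{stress}, with $\mu=C/r$, bounds the integral from below by $-Cr^{-4}$. Also $r'=\delta/(2r)$, $r''=-\delta^2/(4r^3)$ and $1/r\le\delta$. Hence $h''(t)\ge-C\delta r^{-3}$.

\medskip
{\bf Step 3.} For a large absolute constant $C_1$, let $f(t)=\tilde g(t)-C_1\delta^{-1}(r(t)-r(0))$. At each $t>0$, this continuous function is touched from below by a function with positive second derivative. So $f$ is convex. Since $|f-g|\lesssim\ell^{1/2}+\delta t$, the result follows.
\end{proof}

\begin{corollary}\label{velocity}
The limit $c=\lim_{t\to+\infty}X(t)/t=O(\ve)$ exists. There is $\nu\in\R$ such that, for all $\ell\ge\ve^{-1}$ and $T>0$, eventually
\begin{equation}\label{affine}
\big|G_\ell(t_0+t,y+ct)-G_\ell(t_0,y)-\nu t\big|\lesssim\ell^{1/2}+\ell^{-1/2}|t|\qquad(|t|\le T).
\end{equation}
If $T\ge\ve^{-3/2}$, then for $t_0$ large
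\begin{equation}\label{drift}
|X(t_0+T)-X(t_0)-cT|\lesssim T^{2/3}.
\end{equation}
\end{corollary}

\begin{proof}
Take $t_0=y=0$ in Proposition \ref{convex}. Let $t_1\to\infty$ along a sequence realizing the lower limit of $g(t_1)/t_1$, then let $t\to\infty$, and finally $\ell\to\infty$. This shows that $\cU_\infty(v)=\lim\cU(t,vt)/t$ exists for $|v|\le\frac14$.

The function $\cU_\infty$ is convex, and $\cU_x(t,vt)$ converges at each point $v$ where $\cU_\infty$ is differentiable. Suppose that such a $v$ lies strictly between the lower and upper limits of $X(t)/t$. By \eqref{tail}, $\cU_x(t,vt)$ would then oscillate between $O(\ve^2)$ and $E-O(\ve^2)$. Hence $c$ exists.

Let $\nu=\cU_\infty(c)$ and apply Proposition \ref{convex} with $v=c$. For $t\ge0$, let $t_1\to+\infty$ and use $g(t_1)/t_1\to\nu$. For $t\le0$, take $t_1=-t_0$ and use $g(-t_0)=o(t_0)$ and $g(0)=\nu t_0+o(t_0)$. This gives the upper bound in \eqref{affine}. Exchanging the two points gives the lower bound.

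Finally, let $\Delta=X(t_0+T)-X(t_0)-cT$. Apply \eqref{affine} with $\ell=T^{2/3}$, at $y=X(t_0)$ and at $y=X(t_0)+\Delta$, and subtract. By \eqref{tail},
\[
\cU(t,X(t)+x)-\cU(t,X(t))=E\max(x,0)+O(1+\ve^2|x|).
\]
We obtain $E|\Delta|\lesssim T^{2/3}+\ve^2|\Delta|$, which is \eqref{drift}.
\end{proof}

\subsection{Lines crossed by little radiation}

\begin{proposition}\label{tube}
Let $\ell\ge\ve^{-1}$ and $r=\ell^{3/4}$. Eventually, if $y\ge X(t_0)+\eta\ell$, there is $x_*\in[y,y+8\eta\ell]$ such that
\[
u=\phi-1,\qquad \zeta(t,x)=\chi\Big(\frac{t-t_0}\ell\Big)\chi\Big(\frac{x-x_*-c(t-t_0)}r\Big)
\]
satisfy
\[
\|D_c(\zeta u)\|_{L^2(\R^2)}^2+\|(\Box+4)(\zeta u)\|_{L^2(\R^2)}^2\lesssim r\ell^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\rho_0$ be a maximizer for $G_{2\ell}(t_0,y)$, and set $x_*=y+2\ell\rho_0$. For $i=1,2$ define
\begin{align*}
V(t,x)&=\cU(t_0+t,x_*+ct+x)-\cU(t_0,x_*)-\nu t,\\
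B_i(x)&=i\ell\Big(\Psi\Big(\rho_0+\frac x{i\ell}\Big)-\Psi(\rho_0)\Big).
\end{align*}
Since $\Psi''\ge1$, we have $B_1-B_2\ge x^2/(4\ell)$. So $\max_x(V(0,x)-B_i(x))=0$ for both $i$. By \eqref{affine} for $G_\ell$ and $G_{2\ell}$,
\[
\big|\max_x\big(V(t,x)-B_i(x)\big)\big|\lesssim\ell^{1/2}\qquad(|t|\le2\ell).
\]
Thus $V\le B_2+C\ell^{1/2}$, and for each $t$ there is $x_t$ with $V(t,x_t)\ge B_1(x_t)-C\ell^{1/2}$. These two bounds force $|x_t|\le C_2r$, for an absolute constant $C_2\ge10$.

By \eqref{tail}, $a:=\Psi'(\rho_0)=E-O(\ve^2)$. As $r/\ell\ll\eta$, it follows that $B_i(x)=ax+O(\ell^{1/2})$ for $|x|\le4C_2r$. On this interval the convex function $V(t,x)-ax$ is at most $C\ell^{1/2}$, and at $x_t$ it is at least $-C\ell^{1/2}$. Hence
\begin{equation}\label{flat}
|V(t,x)-ax|\lesssim\ell^{1/2}\qquad(|t|\le2\ell,\ |x|\le2C_2r).
\end{equation}
By convexity again, the energy in $|x|\le C_2r$ is at most $\mu=C\ell^{1/2}/r=C\ell^{-1/4}$. This tube lies to the right of the kink, because $r+\ve\ell\ll\eta\ell$.

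Since $V_{tt}=\fs_c$, two integrations by parts and \eqref{flat} give $\iint\zeta^2\fs_c\lesssim r\ell^{-1/2}$. A partition of unity in time writes $\zeta^2$ as a sum of $O(\ell/r)$ squares, to each of which Lemma \ref{stress} applies at scale $2r$. Therefore
\[
\iint\zeta^2\big((D_cu)^2+u^4\big)\lesssim r\ell^{-1/2}+\frac\ell r\Big(\frac\mu r+r\mu^3\Big)\lesssim r\ell^{-1/2}.
\]
The terms in which a derivative falls on $\zeta$ contribute $O(r^{-2}\ell\mu)$, which is smaller.
\end{proof}

\section{Radiation away from the kink}

\begin{proposition}\label{far}
Let $0<\lambda\le1$, $0<b<\frac12$, $K>0$ and $\Theta\in C_c^\infty(\R\setminus\{0\})$. If $\ve$ is small enough in terms of these, and $\ve^{-b}\le R\le\ve^{-1/2}$, then for all large $t$ and all $|y-X(t)|\le1$,
\[
\Big\|P_{>\lambda}\Big(\Theta(\cdot/R)\big(\bphi(t,y+\cdot)-(\sgn,0)\big)\Big)\Big\|_\cH\le\ve^K .
\]
\end{proposition}

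By the symmetry $\phi\mapsto-\phi(t,-x)$, we may assume that $\Theta$ is supported in $(0,\infty)$.

\subsection{Setting of the induction}
Fix a large integer $J$. For $0\le j\le J$ let
\begin{gather*}
\theta=\ve^{1/30},\qquad T_j=\ve^{-1}\theta^{-j/4},\qquad a_j=\theta^{1/2}T_j^{-1/4},\qquad d=\ve^{-b/2},\\
\lambda_j=\tfrac14100^{j-J}\lambda,\qquad P_j=P_{>\lambda_j},\qquad \Omega_j=\{x\ge X(t)+(j+2)d\}.
\end{gather*}
We also fix a large integer $M$. Constants in this section may depend on $\lambda,b,J,M$. A quantity is \emph{negligible}, written $\negl$, if it is $O(\ve^{K'})$ with $K'$ as large as we wish once $M$ is large. For instance, $T_J^Cd^{-M}$ is negligible.

Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Define
\[
u=\chi_0(x-X(t)-d)(\phi-1),\qquad \bu=\Lambda u+iu_t .
\]
By \eqref{orb}, $\|\bu(t)\|_{L^2}\lesssim\ve$ and
\[
(\Box+4)u=F:=-6u^2-2u^3+F_0,
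\]
where $F_0$ is supported in $|x-X(t)-d|\le1$ and $\|F_0(t)\|_{L^2}\lesssim\ve$.

We use two local norms,
\[
|f|_x=\|f\|_{L^2(x-1,x+1)},\qquad [f](x)=\|\langle x-\cdot\rangle^{-M}f\|_{L^2}.
\]
A multiplier $m(D)$ with $|m^{(k)}(\xi)|\lesssim\langle\xi\rangle^{-k}$ for all $k$ has a kernel that decays rapidly away from $0$, so $[m(D)f]\lesssim[f]$. In particular, $[\bu]$ is comparable to $[u]+[u_x]+[u_t]$.

For a large constant $\ell_0$, fixed in Lemma \ref{free}, let
\[
\omega(t,x)=\langle(t,x)/\ell_0\rangle^{-M},\qquad n=\omega^2*u^2,
\]
the convolution being in space and time. Then $n\lesssim\ve^2$. Both $n^{1/2}$ and $[f]$ change by at most a factor $C\langle x-y\rangle^M$ between points $x$ and $y$. For $Z\subset\R^2$, with time slices $Z_t$, define
\[
\|f\|_{Z,T}=\sup_t\|[f]\|_{L^2(Z_t)}+\theta^{-1/2}\|n^{1/2}[f]\|_{L^2(Z)}+T^{-1/4}\|\Lambda^{-1}f\|_{L^2_tL^\infty_x(Z)} .
\]
We prove by induction on $j\le J$ that, eventually in $(t_0,x_0)$,
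\begin{equation}\label{Hj}
\|P_j\bu\|_{Z,T_j}\le a_j,\qquad\text{where }Z=\Omega_j\cap\{|t-t_0|,|x-x_0|\le T_j\}.
\end{equation}
For $j=0$ the left side is $O(\ve^{3/4})$, while $a_0=\ve^{4/15}$.

Assume \eqref{Hj} for some $j<J$. Write $T=T_j$ and $a=a_j$, so that $T^{1/2}a^2=\theta$. Split each function as $f=f^s+f^h$, with $f^h=P_jf$. The function
\[
h_0(t)=\|u^h(t)\|_{L^\infty(Z_t)}^2
\]
satisfies $\int h_0\le\theta$. We work in the smaller region
\[
Z'=\{|t-t_0|,|x-x_0|\le T/2,\ x\ge X(t)+(j+2)d+d/4\}.
\]
The equation gives $[u^s]+[u^s_{tt}]\lesssim[u]+[F_0]$. By Sobolev's inequality on unit time intervals,
\begin{equation}\label{slow}
[\bu^s]\lesssim n^{1/2}+\negl\qquad\text{in }\Omega_0 .
\end{equation}

\subsection{Normal form}
Let $\Gamma$ be the symmetric bilinear multiplier with symbol $\frac34(3+\xi_1^2+\xi_1\xi_2+\xi_2^2)^{-1}$. Define
\[
N_1=\Gamma(u_t,u_t)+\Gamma(u_x,u_x)+2\Gamma(u,u),\qquad N_2=2\partial_x\Gamma(u_x,u_t)-4\Gamma(u,u_t).
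\]
Computing symbols, we find
\[
\partial_tN_1=N_2+2\Gamma(F,u_t),\qquad \partial_tN_2+\Lambda^2N_1=6u^2+2\partial_x\Gamma(u_x,F)-4\Gamma(u,F).
\]
With $\bN=\Lambda N_1+iN_2$, it follows that
\[
(\partial_t+i\Lambda)(\bu+\bN)=\mathcal R:=2\Lambda\Gamma(F,u_t)+i\big(F_0-2u^3+2\partial_x\Gamma(u_x,F)-4\Gamma(u,F)\big).
\]

\begin{lemma}
We have $[P_{j+1}\bN]\lesssim\ve[\bu^h]$ everywhere. For $(t,x)\in Z'$,
\begin{align}
|\Lambda^{-1}P_{j+1}\bN|&\lesssim\big(n^{1/2}+[\bu^h]\big)[\bu^h]+\negl,\label{quad}\\
|P_{j+1}\mathcal R|_x&\lesssim\big(n+h_0(t)\big)[\bu^h]+\negl.\label{cub}
\end{align}
\end{lemma}

\begin{proof}
After a linear change of variables, the kernel of $\Gamma$ is a two-dimensional Bessel potential. The kernel and its gradient are $O(|z|^{-1}e^{-|z|/2})$. Hence they belong to $L^1\cap L^1_{z_1}L^2_{z_2}$, even with a small exponential weight. So $\Gamma$, $\partial_x\Gamma$ and $\Lambda\Gamma$ map $L^\infty\times L^2$ and $L^2\times L^2$ into $L^2$, with exponential decay in the distances between the supports of the arguments and the point of observation. This decay absorbs all polynomial weights, and it makes the contribution of $F_0$ negligible in $Z'$.

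Split every factor into its two parts. The operator $P_{j+1}$ vanishes for $|\xi|\le50\lambda_j$, so it kills products of at most four slow factors. Every remaining term of $\bN$ thus has a factor $\bu^h$. Bounding the other factor by $\ve$, or by \eqref{slow}, gives the first claim and \eqref{quad}.

Each term of $\mathcal R$ pairs $u^2$ or $u^3$ with one function $g\in\{u,u_x,u_t\}$. We estimate $g$ locally in $L^2$ and the other factors locally in $L^\infty$, where $|u|\lesssim n^{1/2}+h_0^{1/2}$ up to negligible terms. Terms containing $g^h$ are bounded by $(n+h_0)[\bu^h]$. The others contain $g^s$ and a factor $u^h$, and are bounded by $n^{1/2}(n^{1/2}+h_0^{1/2})[\bu^h]$. This proves \eqref{cub}.
\end{proof}

\subsection{Linear estimates}
Let $P^\pm=\chi_1(\pm D/\lambda_j)$, where $\chi_1$ is smooth, equal to $0$ on $(-\infty,25]$ and to $1$ on $[50,\infty)$. On the support of $P^\pm$, the group velocity satisfies $\pm\Lambda'(\xi)\ge12\lambda_j$. By non-stationary phase, the kernels of $e^{-it\Lambda}P^\pm$ and $e^{-it\Lambda}(P^\pm)^2$ are
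\begin{equation}\label{kernel}
O\big((|t|+|x|)^{-\infty}\big)\qquad\text{when }\pm x\sgn t\le8\lambda_j|t|\text{ and }|t|+|x|\ge1 .
\end{equation}

\begin{lemma}\label{free}
If $\ell_0$ is large enough, then for all $f\in L^2$ and $x_1\in\R$, the function $w=e^{-it\Lambda}P^\pm f$ satisfies
\[
\|w\|_{Z',T}+\big\|[w](t,x_1+ct)\big\|_{L^2_t}\lesssim\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We treat $P^+$. For $P^-$, replace $\partial_t+\partial_x$ by $\partial_t-\partial_x$ and reverse all velocities.

The first part of the norm is controlled by unitarity. The third follows from H\"older's inequality in time and the Strichartz estimate $\|\Lambda^{-1}e^{-it\Lambda}f\|_{L^4_tL^\infty_x}\lesssim\|f\|_{L^2}$. The latter is the usual consequence of the dispersive bound $2^{3i/2}|t|^{-1/2}$ at frequency $2^i$.

\medskip
{\bf Step 1.} \emph{Slow curves.} Let $\xi_0(t)$ be a measurable function on a set of times, with $\xi_0(t)-\xi_0(s)\le4\lambda_j(t-s)$ for $t>s$. By \eqref{kernel} and unitarity, the operator $e^{-i(t-s)\Lambda}(P^+)^2$, localized to unit neighborhoods of $\xi_0(s)$ and $\xi_0(t)$, has norm $O(\langle t-s\rangle^{-2})$. The $TT^*$ argument and Schur's test give
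\begin{equation}\label{curve}
\int|w(t)|_{\xi_0(t)}^2\,dt\lesssim\|f\|_{L^2}^2 .
\end{equation}
Summing over translates, the same bound holds for $[w]$. This covers the lines $x_1+ct$.

\medskip
{\bf Step 2.} \emph{The density $n$ is carried by slow curves.} Let $\partial_+=\partial_t+\partial_x$ and $Q=\omega^2*\partial_+\cU$. By \eqref{tail} and conservation of energy and momentum, the oscillation of $Q$ on $Z'$ is $O(\ve^2)$. Moreover
\[
Q_x=\omega^2*\big(\tfrac12(\partial_+\phi)^2+W(\phi)\big),\qquad Q_t=\omega^2*\big(\tfrac12(\partial_+\phi)^2-W(\phi)\big).
\]
In $Z'$ we may replace $\phi$ by $1+u$, with negligible error, and $W(1+u)=2u^2(1+O(\ve))$. In particular $n\le Q_x+\negl$.

For all $(\tau,\xi)$,
\[
4(1-2\lambda_j)\le(\tau+\xi)^2+4\big(1-\chi(\xi/\lambda_j)\big)^2+C\frac{(\tau^2-\xi^2-4)^2}{1+\tau^2+\xi^2}.
\]
Indeed, if $|\xi|\le\lambda_j$ and the first term is less than the left side, then $|\tau|\le2-\lambda_j$. Apply this inequality to the Fourier transform of $\omega u$, with $\omega$ centered at a point of $Z'$. We have
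\[
\|(\Box+4)(\omega u)\|_{H^{-1}(\R^2)}+\|(\partial_+\omega)u\|_{L^2}+\|[P_j,\omega]u\|_{L^2}\lesssim(\ve+\ell_0^{-1})\|\omega u\|_{L^2}+\negl,
\]
with a constant independent of $\ell_0$. For $\ell_0$ large and $\ve$ small, we obtain
\[
4(1-3\lambda_j)\,n\le(1+\lambda_j)\,\omega^2*(\partial_+u)^2+C\,\omega^2*(u^h)^2+\negl .
\]
Consequently, in $Z'$,
\[
Q_t+4\lambda_jQ_x\ge-h(t),\qquad h=C\langle\cdot\rangle^{-2}*h_0+\negl,\qquad\int_{|t-t_0|\le T}h\lesssim\theta .
\]

Set $\tilde Q=Q+\int_{t_0}^th+\theta x/T$. Then $\tilde Q_x>0$, and the oscillation of $\tilde Q$ on $Z'$ is $O(\theta)$. A segment that joins two points of $Z'$ with velocity greater than $4\lambda_j$ stays in $Z'$, and $\tilde Q$ increases strictly along it. So every level set $\{\tilde Q=m\}\cap Z'$ is the graph of a function $\xi_m(t)$ as in Step 1. Changing variables from $x$ to $m$ gives
\[
\iint_{Z'}\tilde Q_x\,[w]^2\,dx\,dt=\iint[w]^2(t,\xi_m(t))\,dt\,dm\lesssim\theta\|f\|_{L^2}^2 .
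\]
This controls the second part of the norm.
\end{proof}

We also need an inhomogeneous version. Let $I$ be an interval of length at most $T$ with an endpoint $t_*$. Suppose that $f$ and $m\ge0$ satisfy, for all $s\in I$ and all subintervals $I'$,
\begin{equation}\label{dual}
\|f(s)\|_{L^2}\lesssim m(s),\qquad\Big\|\int_{I'}e^{is\Lambda}P^\pm f(s)\,ds\Big\|_{L^2}\lesssim\|m\|_{L^2(I')} .
\end{equation}
Then
\begin{equation}\label{ret}
\Big\|\mathbf 1_I(t)\int_{t_*}^te^{-i(t-s)\Lambda}P^\pm f(s)\,ds\Big\|_{Z',T}\lesssim|\log\ve|\,\|m\|_{L^2(I)} .
\end{equation}
To see this, bisect $I$ repeatedly until the pieces have length at most $1$. The triangle of integration in $(t,s)$ splits into $O(|\log\ve|)$ generations of rectangles, plus diagonal blocks. On a rectangle, use \eqref{dual} and Lemma \ref{free}. On a diagonal block, use Minkowski's inequality and Lemma \ref{free}. Within one generation the time intervals are disjoint, so the bounds add in $\ell^2$.

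For an arbitrary $f$, Minkowski's inequality bounds the left side of \eqref{ret} by $C\|f\|_{L^1L^2}$.

\subsection{The induction step}
Let $L=\lambda_jT/100$ and $Z_1=\Omega_{j+1}\cap\{|t-t_0|,|x-x_0|\le L\}$. We claim that eventually
\begin{equation}\label{gain}
\|P_{j+1}\bu\|_{Z_1,T}\lesssim\theta^{1/2}a .
\end{equation}
A square of size $T_{j+1}$ is covered by $O(\theta^{-1/2})$ squares of size $L$. So \eqref{gain} bounds the norm in \eqref{Hj} at level $j+1$ by $C\theta^{1/4}a$. This is less than $a_{j+1}=\theta^{1/16}a$, and the induction closes.

To prove \eqref{gain}, we may assume that $Z_1$ is not empty. Then $X(t_0)\le x_0+2L$. Set $V=P_{j+1}(\bu+\bN)$, and note that $[V]\lesssim[\bu^h]$.

\medskip
{\bf Step 1.} \emph{Choice of a line.} Apply Proposition \ref{tube} with $\ell=L/\eta\ge2T$ and $y=x_0+3L$. Since $c=O(\ve)$, for $|\xi|\ge\lambda_j/2$ we have
\[
1+|\tau|+|\xi|\lesssim|\xi+c\tau|+|\tau^2-\xi^2-4| .
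\]
Hence $\|P_j(\zeta u)\|_{H^1(\R^2)}^2\lesssim r\ell^{-1/2}$. Average over the lines of velocity $c$ within distance $r/4$ of the axis of the tube. We find such a line $x_1(t)$ with
\begin{equation}\label{line}
\Big(\int_{|t-t_0|\le T}[V]^2(t,x_1(t))\,dt\Big)^{1/2}\lesssim\ell^{-1/4}\lesssim\eta^{1/4}\theta^{-1/2}a=\theta a .
\end{equation}
Since $r+\ve T\ll L$, we have $x_0+2L\le x_1(t)\le x_0+12L$ for $|t-t_0|\le T$.

\medskip
{\bf Step 2.} \emph{Propagation from the line.} Let $\psi=\chi_0(x_1(t)-x)$. Then
\[
(\partial_t+i\Lambda)(\psi V)=\psi P_{j+1}\mathcal R+f_3,\qquad f_3=\psi_tV+i[\Lambda,\psi]V .
\]
The commutator is bounded on $L^2$, and the kernel of $\Lambda$ is $O(e^{-2|x|})$ at infinity. Thus
\[
|f_3|_x\lesssim e^{-|x-x_1(t)|}\,[V](t,x_1(t)).
\]
We estimate $V$ at points $(t,x)$ within horizontal distance $d/4$ of $Z_1$. This determines $\|V\|_{Z_1,T}$ up to a negligible error. At such points $V=(P^++P^-)(\psi V)+\negl$.

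Write Duhamel's formula for $P^\pm(\psi V)$, starting from the time $t_\pm=t_0\pm T/10$. By \eqref{kernel}, the kernel from $(s,y)$ to $(t,x)$ decays rapidly when $y-x\le8\lambda_j|t-s|$. On the support of the data at $t_\pm$,
\[
y-x\le14L\le8\lambda_j|t-t_\pm| .
\]
So the data contribute a negligible amount. The same is true for the part of $\psi P_{j+1}\mathcal R$ where $y\le x_0-2L$ or $y\le X(s)+(j+2)d+d/2$, since there $y-x\le-d/4+C\ve|t-s|$.

The rest of this source is supported in $Z'$, at distance more than $1$ from its boundary. By \eqref{cub}, it equals $f_1+f_2+\negl$, where
\[
|f_1|_x\lesssim\mathbf 1_{Z'}h_0[\bu^h],\qquad|f_2|_x\lesssim\mathbf 1_{Z'}n[\bu^h].
\]
By \eqref{Hj}, $\|f_1\|_{L^1L^2}\lesssim\theta a$. By Lemma \ref{free} and duality, \eqref{dual} holds for $f_2$ with $m(s)=\theta^{1/2}\|n^{1/2}[\bu^h]\|_{L^2(Z_s)}$, and for $f_3$ with $m(s)=[V](s,x_1(s))$. In both cases $\|m\|_{L^2}\lesssim\theta a$, by \eqref{Hj} and \eqref{line}. Therefore \eqref{ret} gives
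\[
\|V\|_{Z_1,T}\lesssim|\log\ve|\,\theta a .
\]

\medskip
{\bf Step 3.} \emph{Removal of the normal form.} The first two parts of $\|P_{j+1}\bN\|_{Z_1,T}$ are $O(\ve a)$. In $Z_1$ we have $[\bu^h]\lesssim a$ and $n^{1/2}[\bu^h]\lesssim\|n^{1/2}[\bu^h]\|_{L^2(Z_t)}$. By \eqref{quad}, the third part is at most
\[
CT^{-1/4}\big(\theta^{1/2}a+T^{1/2}a^2\big)\lesssim\theta^{1/2}a .
\]
This proves \eqref{gain}.

\begin{proof}[Proof of Proposition \ref{far}]
Choose $J$ with $a_J\le\ve^{K+1}$. For $t$ large, the support of $\Theta((\cdot-y)/R)$ lies well inside the region $Z$ of \eqref{Hj}, taken with $j=J$ and center $(t,X(t))$. There $u=\phi-1$, and
\[
\|\Theta((\cdot-y)/R)P_J(u,u_t)\|_\cH\lesssim a_J .
\]
The operator $P_{>\lambda}\Theta((\cdot-y)/R)(1-P_J)$ has norm $O(R^{-\infty})$, because the two frequency supports are $\lambda/4$ apart.
\end{proof}

\section{End of the proof of Theorem \ref{TH}}

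\subsection{The solution near the kink}
Let
\[
\delta(R)=\limsup_{t\to+\infty}\|\varphi(t)\|_{\cH(-R,R)} .
\]

\begin{proposition}\label{near}
For every integer $N\ge1$ there is $b>0$ such that $\delta(\ve^{-b})\le\ve^N$ for all small enough $\ve$.
\end{proposition}

\begin{proof}
Let $J=100N$, $b=4^{-J}/1000$ and $R_j=\ve^{-4^jb}$. Suppose that $\delta(R_0)>\ve^N$ for a sequence of solutions with $\ve\to0$. We omit the index of the sequence.

Since $\delta(R_J)\lesssim\ve$, there is $j<J$ with $\delta(R_{j+1})\le\ve^{-1/100}\delta(R_j)$. Put $R=R_j$, $S=R^4$ and $\delta=\delta(R)$. Then
\[
S\le\ve^{-1/1000},\qquad\delta>\ve^N,\qquad\delta(S)\le\ve^{-1/100}\delta .
\]
In this proof, $\negl$ means $O(\ve^K)$ for every $K$. This includes $O(R^{-\infty})$.

\medskip
{\bf Step 1.} \emph{Linear approximation.} Take a large time $t_0$, and translate so that $t_0=0$ and $y(t_0)=0$. With $\sigma=\sigma(t_0)$ and $\gamma=(1-\sigma^2)^{-1/2}$, let
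\[
\tilde H=H(\gamma(x-\sigma t)),\qquad u=\phi-\tilde H .
\]
Then
\begin{equation}\label{ueq}
(\Box+6\tilde H^2-2)u=-6\tilde Hu^2-2u^3 .
\end{equation}
For $|t|\le S$ we have $\|(u,u_t)\|_\cH+\|\tilde H-H\|_{L^\infty}\lesssim\ve S$, so $|u_{tt}+\cL u|\lesssim\ve S|u|$.

Let $u_1$ solve $\partial_t^2u_1+\cL u_1=0$, with data the projection of $\chi(\cdot/S)\varphi(t_0)$ onto $Y_0^\perp$. The projection changes the data by $O(e^{-S})$. For all $t$, we have $\|(u_1,\partial_tu_1)\|_\cH\lesssim\ve^{-1/100}\delta$. The linear group has norm $O(\langle t\rangle)$ on $\cH$ and finite speed of propagation. Duhamel's formula therefore gives
\begin{equation}\label{approx}
\|(u-u_1,\partial_t(u-u_1))(t)\|_{\cH(|x|\le S/2-|t|)}\lesssim\ve^{1/2}\delta .
\end{equation}
Write
\[
u_1=z(t)Y_1+\cA w,\qquad w=\big(\Lambda^2(\Lambda^2-3)\big)^{-1}\cA^*u_1 .
\]
Then $\ddot z+3z=0$, and $w$ is a free wave with $\|(w,w_t)\|_{H^3\times H^2}\lesssim\ve^{-1/100}\delta$.

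\medskip
{\bf Step 2.} \emph{Nonzero frequencies are small.} For each fixed $\lambda\in(0,1]$, if $\ve$ is small and $t_0$ is large, then
\begin{equation}\label{hi}
\|P_{>\lambda}(w,w_t)(t)\|_{H^3\times H^2(|x|\le2R^3)}\lesssim_\lambda\ve^{1/2}\delta\qquad(|t|\le2R^3).
\end{equation}
Indeed, let $t_1=R^{7/2}$. The group speeds involved lie between $\lambda/5$ and $1$. By non-stationary phase, the left side is determined, up to a negligible error, by $\Theta(\cdot/t_1)\cA^*(u_1,\partial_tu_1)(t_1)$. Here $\Theta\in C_c^\infty(0<|x|<3)$ equals $1$ for $\lambda/10\le|x|\le2$.

On the support of this cutoff, we may replace $H$ and $\tilde H$ by $\sgn x$ with negligible error. By \eqref{approx}, we may replace $u_1$ by $\phi-\sgn x$ with error $O(\ve^{1/2}\delta)$. Move the derivatives in $\cA^*$ outside the cutoff, and apply Proposition \ref{far} to the resulting terms. This gives \eqref{hi}.

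From now on, $w^s=\chi(D)w$.

\medskip
{\bf Step 3.} \emph{Four quantities control the solution.} Let $h$ be the Schwartz kernel of $\chi(D)(\Lambda^2(\Lambda^2-3))^{-1}$, and define
\[
q(t)=\big(\langle\varphi_1,Y_1\rangle,\langle\varphi_2,Y_1\rangle,\langle\varphi_1,\cA h\rangle,-\langle\varphi_1,\cA h'\rangle\big)(t),\qquad\beta=\limsup_{t\to+\infty}|q(t)| .
\]
Let $|t|\le2R^3$. Since $u_1\perp Y_0$, estimates \eqref{approx} and \eqref{lip} give $|\sigma(t)-\sigma|+|y(t)-\sigma t|\lesssim\ve^{1/2}\delta$. Hence
\begin{equation}\label{q}
q(t)=\big(\|Y_1\|_{L^2}^2z(t),\|Y_1\|_{L^2}^2\dot z(t),w^s(t,0),w^s_x(t,0)\big)+O(\ve^{1/2}\delta).
\end{equation}
For $t_0$ large, all four entries are therefore $O(\beta')$, where $\beta'=\beta+\ve^{1/2}\delta$.

We now solve the equation for $w^s$ in the variable $x$. Its time spectrum lies in $2\le|\tau|\le\sqrt5$. So
\[
w^s(\cdot,x)=A_x*w^s(\cdot,0)+B_x*w^s_x(\cdot,0),
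\]
where $\hat A_x$ and $\hat B_x$ are
\[
\cos\big(x\sqrt{\tau^2-4}\big)\qquad\text{and}\qquad\frac{\sin(x\sqrt{\tau^2-4})}{\sqrt{\tau^2-4}},
\]
each multiplied by $\chi(\tau/6)\chi_0(\langle x\rangle^2(\tau^2-4))$. The $k$-th derivatives of these symbols are $O(\langle x\rangle^{2k+1})$. Thus $A_x$, $B_x$ and their derivatives in $t$ are $O(\langle x\rangle(1+|t|/\langle x\rangle^2)^{-K})$ for all $K$. The same holds for the kernels representing $w_x^s$. Using the equation for higher $x$-derivatives, we get for every $\alpha$
\begin{equation}\label{poly}
|\partial^\alpha w^s(t,x)|\lesssim_\alpha\langle x\rangle^3\beta'\qquad(|t|\le R^3,\ |x|\le R).
\end{equation}
Together with \eqref{approx} and \eqref{hi}, this gives $\|\varphi(t_0)\|_{\cH(-R,R)}\lesssim R^4\beta'$ for all large $t_0$. Hence $\delta\lesssim S\beta'$, and so
\[
\delta\lesssim\ve^{-1/1000}\beta,\qquad\ve^{1/2}\delta\lesssim\ve^{2/5}\beta,\qquad\beta'\lesssim\beta .
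\]

\medskip
{\bf Step 4.} \emph{Passage to the limit.} Choose $t_0$ with $|q(t_0)|\ge\beta/2$, and so large that \eqref{hi} holds for each fixed $\lambda=1/i$ from some point of the sequence on. For $|x|\ge R$ we have $|\partial^\alpha w^s|\lesssim\ve^{-1/50}\beta\le|x|^{C}\beta$, with $C=C(N)$. With \eqref{poly}, this bounds $\partial^\alpha w^s/\beta$ by a fixed polynomial in $x$, for all $x$ and all $|t|\le R^3$.

Along a subsequence, $z/\beta\to z_\infty$ and $w^s/\beta\to w_\infty$ in $C^\infty_{\rm loc}$. By \eqref{q}, $(z_\infty,w_\infty)\ne(0,0)$. The limit $w_\infty$ is a free wave with $|w_\infty|\lesssim\langle x\rangle^3$. By \eqref{hi}, its spatial spectrum is contained in $\{0\}$.

Thus $w_\infty=\sum_{k\le3}\alpha_k(t)x^k$, with bounded coefficients satisfying $\ddot\alpha_k+4\alpha_k=(k+2)(k+1)\alpha_{k+2}$. A nonzero $\alpha_3$ or $\alpha_2$ would force $\alpha_1$ or $\alpha_0$ to grow linearly. Hence $U=zY_1+\cA w^s$ satisfies
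\[
U/\beta\to U_\infty=\operatorname{Re}\big(A_0e^{i\sqrt3t}\big)Y_1+\operatorname{Re}\big(e^{2it}(AY_2+BY_3)\big),\qquad(A_0,A,B)\ne0 .
\]

\medskip
{\bf Step 5.} \emph{Testing against a wave packet.} Let $k_*\in\{2\sqrt2,\pm2\sqrt3\}$. Take $\alpha\in C_c^\infty(k_*-\frac1{10},k_*+\frac1{10})$ with $\alpha(k_*)=1$, and set
\[
g_0=\int\alpha(k)e^{i(kx-\Lambda(k)t)}dk,\qquad g=\cA g_0,\qquad\tilde g(t,x)=g\big(\gamma(t-\sigma x),\gamma(x-\sigma t)\big).
\]
By Lorentz invariance, $(\Box+6\tilde H^2-2)\tilde g=0$. The group speeds lie in $[0.8,0.9]$. So $g_0$, $g$, $\tilde g$ and their derivatives decay rapidly in $(t,x)$ outside $|t|/2\le|x|\le2|t|$. From \eqref{ueq},
\[
\int_{-R}^R\!\int\tilde g\,(6\tilde Hu^2+2u^3)\,dx\,dt=\Big[\int(u\tilde g_t-u_t\tilde g)\,dx\Big]_{t=-R}^{t=R}.
\]
At $t=\pm R$, only the region $R/2\le|x|\le2R$ matters. On each of its two components, up to negligible errors, $u=\phi-\sgn x$ and $\tilde g$ is a free wave with frequencies $|\xi|\ge2$. By Proposition \ref{far}, the right side is negligible, and in particular it is $o(\beta^2)$.

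For $|t|\le R$ and $|x|\le3R$, we have
\[
|u|\lesssim\min(\ve S,\ve^{-1/50}\beta),\qquad|u-U|\lesssim\ve^{2/5}\beta,\qquad|\tilde g\tilde H-gH|\lesssim\ve R .
\]
The region $|x|\ge3R$ is negligible. Therefore
\begin{equation}\label{test}
\int_{-R}^R\!\int gH\,(U/\beta)^2\,dx\,dt\to0 .
\end{equation}

We pass to the limit by dominated convergence. The terms containing $Y_1$ have an exponentially decaying weight in $x$. The other terms have the form $P(H)\,\partial_x^ig_0\,\partial_x^lw^s\,\partial_x^mw^s$, with $P$ a polynomial. The product of the last three factors has spatial spectrum in $\frac12\le|\xi|\le6$. So the $x$-integral is unchanged if we replace $P(H)$ by its smooth frequency localization to a neighborhood of that set, which is a Schwartz function.

A Schwartz function of $x$, multiplied by a polynomial in $x$ and by $\partial_x^ig_0$, is integrable on $\R^2$. This gives the domination. Undoing the replacement in the limit, we obtain
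\[
\int_\R\Big(\int_\R gHU_\infty^2\,dx\Big)dt=0 .
\]

The function $U_\infty^2$ is a trigonometric polynomial in $t$, with positive frequencies $2-\sqrt3$, $2\sqrt3$, $2+\sqrt3$ and $4$. Only $\Lambda(k_*)$ belongs to $\Lambda(\operatorname{supp}\alpha)$, and the integral in $t$ selects this frequency. As $\Lambda(2\sqrt2)=2\sqrt3$ and $\Lambda(\pm2\sqrt3)=4$, we get
\[
A_0^2\,\mathcal I(Y_1^2,2\sqrt2)=0,\qquad\mathcal I\big((AY_2+BY_3)^2,\pm2\sqrt3\big)=0 .
\]
Lemma \ref{FGR} gives $A_0=A=B=0$, which is a contradiction.
\end{proof}

\subsection{Conclusion. Proof of (\ref{main})}
By Corollary \ref{velocity}, $y(t)/t\to c$. It remains to compare $\sigma(t)$ with $c$. Fix $N\ge4$, and let $\ve$ be small enough for Proposition \ref{near}.

For $t$ large, compare $\phi$ on the time interval $[t,t+1]$ with the moving kink of parameters $(\sigma(t),y(t))$. The local energy estimate for \eqref{ueq} shows that the difference is $O(\ve^N)$ in the energy norm on $|x-y(t)|\le\ve^{-b}-1$. By \eqref{lip},
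\[
|\sigma(t+1)-\sigma(t)|+|y(t+1)-y(t)-\sigma(t)|\lesssim\ve^N .
\]
Summing over $T=\lfloor\ve^{-N/2}\rfloor$ steps gives $|y(t+T)-y(t)-\sigma(t)T|\lesssim1$. Comparing with \eqref{drift}, we find $|\sigma(t)-c|\lesssim T^{-1/3}\lesssim\ve^{N/6}$. Therefore
\[
\limsup_{t\to+\infty}\|\bphi(t,y(t)+\cdot)-\bH_c\|_{\cH(-\ve^{-b},\ve^{-b})}\lesssim\ve^{N/6}.
\]
Since $N$ is arbitrary, this proves \eqref{main} when $\ve$ is below a threshold that depends on $N$ and $I$. For larger $\ve\le\ve_0$, \eqref{main} follows from \eqref{orb} by increasing $C_{N,I}$. \qed

\end{document}
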